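\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\title{The smallest determinantal power of a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\PP{{\mathbf P}}\def\CC{{\mathbf C}}\def\ZZ{{\mathbf Z}}
\def\fsl{\mathfrak{sl}}
\def\cE{\mathcal{E}}\def\cO{\mathcal{O}}
\def\bA{{\mathbf A}}\def\bi{{\mathbf i}}\def\bp{{\mathbf p}}
\def\ra{\rightarrow}\def\lra{\longrightarrow}
\def\qed{\Box}

\begin{document}

\maketitle

\begin{abstract}
We show that any irreducible form of fixed degree $d$ on $\PP^n$ has a power which is a
determinant of linear forms, with exponent at most $\kappa^{n+o(n)}$, where
$\kappa=\prod_{p|d}p^{1/(p-1)}$. This rate is exact for the form with indeterminate
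coefficients, while for the Fermat form the least exponent is $\kappa^{n/2+o(n)}$.
In particular, in any prime degree at least seven, every smooth hypersurface of large dimension
is the set-theoretic support of an Ulrich sheaf whose multiplicity is exponentially smaller
than the Buchweitz-Greuel-Schreyer bound.
\end{abstract}

\section{Introduction}

The geometric theory of Ulrich bundles starts from a classical question: can a hypersurface
$X\subset\PP^n$, with equation $f$ of degree $d$, be defined set-theoretically by a determinant
of linear forms \cite{beauville}? The answer is always positive \cite{BH}, and the problem is
to find the least integer $r=r(f)\ge 1$ such that $f^r$ is such a determinant. For a smooth quadric
this is the rank $2^{\lfloor (n-2)/2\rfloor}$ of the spinor bundles. According to a conjecture of
Buchweitz, Greuel and Schreyer \cite{BGS}, no smooth hypersurface of higher degree carries
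an Ulrich bundle, or even a non split aCM bundle, of smaller rank.

The known bounds are very far apart. If $f$ is a sum of $N$ products of linear forms, the
construction of Backelin and Herzog gives $r(f)\le d^{N-2}$ \cite{BH,BES}; for a general form,
$N$ grows at least like $n^{d-1}$. Much smaller examples exist in low dimensions, such as the
bundles that Manivel derived from prehomogeneous spaces, in a paper that asks how small the rank
can be made in general \cite{manivel}. In the other direction, a linear lower bound for the rank
of Ulrich bundles was obtained in \cite{LRT}. Then Dhillon, Ramanathan and Visscher \cite{DRV},
and Lopez and Takahashi \cite{LT}, found divisibility conditions. Those of \cite{DRV} come from
the $K$-theory of $\PP^n-X$, so they apply to $r(f)$. They involve the constant
$$\kappa=\kappa_d=\prod_{p|d}p^{1/(p-1)},$$
the product being over the primes dividing $d$.

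Our purpose is to show that obstructions of this kind give the correct order of growth.
We prove in Theorem \ref{main} that for fixed $d$, if $X$ is irreducible and contains a linear
space of codimension $s$ in $\PP^n$, then
$$r(f)\le \kappa^{s+o(n)}.$$
One can always take $s=n+1$. It follows that $r(f)=\kappa^{n+o(n)}$ for the form with
indeterminate coefficients, and that $r(f)=\kappa^{n/2+o(n)}$ for the Fermat form. The number of
monomials plays no role, and the rate even tends to one when $d$ is a large prime. The
spinor bound is beaten by an exponential factor on the Fermat cubic, for which
$r(f)=3^{n/4+o(n)}$, and on \emph{all} the smooth hypersurfaces of a given prime degree $d\ge 7$.

This does not disprove the conjecture of \cite{BGS}, and we should explain why. A linear matrix
$M$ with determinant $f^r$ defines an Ulrich sheaf
$$0\lra\cO_{\PP^n}(-1)^{rd}\stackrel{M}{\lra}\cO_{\PP^n}^{rd}\lra\cE\lra 0,$$
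of multiplicity $r$ along $X$. It is sometimes taken for granted that $f\cE=0$, in which case
$\cE$ is a rank $r$ vector bundle on $X$ when $X$ is smooth. But in general $\cE$ only
lives on an infinitesimal neighbourhood of $X$, as is pointed out in \cite{manivel} (see also
\cite{KV}). Our results concern these more general sheaves. They show that in the degrees above,
the conjectured bound cannot be deduced from the identity $\det M=f^r$ alone.

A determinantal representation is an isomorphism $\cO(-1)^m\simeq\cO^m$ over $\PP^n-X$ which is
given by linear forms. When $K$-theory allows it, cancellation provides an isomorphism with poles
along $X$, and the main point is to remove the poles at a subexponential cost (Theorem
\ref{linear}). We first construct a linear matrix of subexponential size which is a $d$-th root of
$f$ outside a small block. We use the given isomorphism to repair that block. Finally we
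linearize the repaired block by Higman's trick \cite{higman}, with the matrix under
construction itself playing the role of the identity blocks that this trick requires.

Some of the tools are borrowed. Twisted tensor products come from the theory of generalized
Clifford algebras \cite{childs,BH}. Our use of Lefschetz operators was suggested by
\cite{IW}. Rectangular factorizations of quadrics are the subject of Hurwitz's problem on sums of
squares, where unexpectedly small complex solutions were found by Hrube\v{s} \cite{hrubes2} (see
also \cite[Theorem 35]{eth}), and they are encoded by nilpotent matrices in \cite{hrubes1}. That many
copies of a function can be computed at a small cost per copy is a familiar idea for branching
programs \cite{potechin,CM}.

\medskip\noindent {\it Conventions}. The base field $K$ is any extension of $\CC$. We let
$S=K[x_0,\ldots,x_n]$ with $n\ge 3$, and $f\in S$ is an irreducible form of degree $d\ge 2$.
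Unless otherwise indicated, implied constants depend only on $d$. A matrix is \emph{linear} if its
entries are linear forms. Matrices over $S$ or $S[1/f]$ are written as maps between $K$-vector
spaces, the extension of scalars being understood.

\section{Almost Ulrich matrices}

\subsection{General construction}

\noindent {\bf Ansatz A}. Our data are
\begin{enumerate}
\item a vector space $W$ of dimension $c\rho$, for some integers $c\ge 4$ and $\rho\ge 1$,
\item a decomposition $W=W^-\oplus W^0\oplus W^+$ with $\dim W^\pm=\rho$, and an endomorphism
$\varepsilon$ that maps $W^-$ isomorphically to $W^+$ and kills $W^0\oplus W^+$.
\end{enumerate}
Then $W$ is an $\fsl_2$-module with weights $-1,0,1$ and raising operator $\varepsilon$. For
$q\ge 1$, let $E$ be the raising operator of $W^{\otimes q}$. Denote by $W_k\subset W^{\otimes q}$
the space of weight $k$, and by $h_k$ its dimension. Recall that $E^k:W_{-k}\ra W_k$ is an
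isomorphism for $k\ge 0$. The weight spaces close to the middle one have almost the same size:

\begin{lemma}\label{weights}
For any $k$, we have $(1-ck^2/q)h_0\le h_k\le h_0$.
\end{lemma}

\noindent {\it Proof}. We have $\sum_kh_kz^k=\chi^q$, where $\chi=\rho(z^{-1}+c-2+z)$. Since
$c\ge 4$, the zeroes of $\chi$ are real and negative. So the symmetric sequence $(h_k)$ is
unimodal, that is $h_0\ge h_1\ge h_2\ge\cdots$. Moreover $\chi\ge 0$ on the unit circle, and
integrating the inequality $1-\cos k\theta\le k^2(1-\cos\theta)$ against $\chi^q$ gives
$$h_0-h_k\le k^2(h_0-h_1)\le k^2(h_0-h_2).$$
Now take the coefficient of $z$ in the identity
$$z\frac{d}{dz}\chi^{q+1}=(q+1)\rho(z-z^{-1})\chi^q.$$
On the left we get $\rho(h_0+(c-2)h_1+h_2)\le c\rho h_0$, and on the right
$(q+1)\rho(h_0-h_2)$. Hence $h_0-h_2\le ch_0/q$. $\qed$

\medskip
We will also need \emph{twisted sums} \cite{childs,BH}. Let $\zeta$ be a primitive $D$-th root of
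unity. Let $Y_1,\ldots,Y_q$ be endomorphisms of degree one of some $\ZZ/D$-graded free modules over
a commutative $\CC$-algebra, and let $\sigma$ act by $\zeta^i$ in degree $i$. On the tensor product
of these modules, set
$$Y=\sum_{i=1}^q\sigma\otimes\cdots\otimes\sigma\otimes Y_i\otimes 1\otimes\cdots\otimes 1.$$
Each summand $b$ satisfies $ba=\zeta ab$, where $a$ is the sum of the previous ones. Since the
Gaussian binomials $\binom{D}{i}_\zeta$ vanish for $0<i<D$, this implies that
\begin{equation}\label{twisted}
Y^D=\sum_{i=1}^q1\otimes\cdots\otimes 1\otimes Y_i^D\otimes 1\otimes\cdots\otimes 1.
\end{equation}

\subsection{Rectangular factorizations}

\subsubsection{The trace pairing}

A linear matrix factorization of the quadric $\langle x,y\rangle=\sum_{i=0}^nx_iy_i$ has size at
least $2^n$. If the matrices are allowed to be rectangular, they can be much smaller.

\begin{lemma}\label{pairing}
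There exist positive integers $\rho_0$ and $w_0$, with $\log\rho_0=O(\sqrt{n}\log n)$ and
$w_0=O(\log n)$, and linear matrices $B,B'$ of size $w_0\rho_0\times\rho_0$ and $C,C'$ of size
$\rho_0\times w_0\rho_0$, such that
$$C(x)B(y)-C'(y)B'(x)=\langle x,y\rangle I_{\rho_0}.$$
\end{lemma}

\noindent {\it Proof}. Let $U,U'$ be vector spaces of dimension $t=\lceil\sqrt{n+1}\rceil$.
It is enough to treat the pairing $\mathrm{tr}(xy)$ between $x\in Hom(U',U)$ and $y\in Hom(U,U')$.
Regard $x$ and $y$ as endomorphisms of $U\oplus U'$, and let $\hat x,\hat y$ be the derivations that
they define on the exterior algebra
$$\wedge(U\oplus U')=\bigoplus_{i,j}L_{i,j},\qquad L_{i,j}=\wedge^iU\otimes\wedge^jU'.$$
Denote by $\alpha_i$ the action of $xy$ on $\wedge^iU$ by derivation, and by $\beta_j$ that of $yx$ on
$\wedge^jU'$. Then on $L_{i,j}$,
\begin{equation}\label{bracket}
\alpha_i-\beta_j=\hat x\hat y-\hat y\hat x.
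\end{equation}
The two products on the right pass through $L_{i-1,j+1}$ and $L_{i+1,j-1}$. If we let
$\lambda_i=(i+1)/(t-i+1)$, then
$$\frac{\dim L_{i-1,j+1}}{\dim L_{i,j}}=\frac{i}{t-i+1}\cdot\frac{t-j}{j+1}
\le\frac{\lambda_i}{\lambda_j},
\qquad \frac{\dim L_{i+1,j-1}}{\dim L_{i,j}}\le\frac{\lambda_j}{\lambda_i}.$$
The sequence $\lambda_i$ increases from $1/(t+1)$ to $t+1$, and $\lambda_{i+1}\le 4\lambda_i$.
Define $0=i_0<i_1<\cdots<i_J=t$ by letting $i_k$ be the first index such that
$\lambda_{i_k}\ge 2\lambda_{i_{k-1}}$, or $i_k=t$ if there is none. Then
$\lambda_{i_k}\le 8\lambda_{i_{k-1}}$ and $J=O(\log t)$.

Consider the space $\bigotimes_{k=0}^J(\wedge^{i_k}U\otimes\wedge^{i_k}U')$, of dimension
$\rho_0\le 4^{t(J+1)}$, where each $\alpha_{i_k}$ and each $\beta_{i_k}$ acts on its own factor.
Since $\alpha_0=0$ and $\alpha_t=\mathrm{tr}(xy)$, we have
$$\mathrm{tr}(xy)I_{\rho_0}=\sum_{k=1}^J\Big((\alpha_{i_k}-\beta_{i_k})
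-(\alpha_{i_{k-1}}-\beta_{i_k})\Big).$$
Apply (\ref{bracket}) to each of these $2J$ differences, and take the direct sums of the
intermediate spaces. After completing by zeroes, this gives the required identity with $w_0=9J$.
$\qed$

\subsubsection{Matrices of forms}

Ansatz A turns this identity into a representation of the Heisenberg algebra, which can be used to
factor arbitrary matrices.

\begin{proposition}\label{factor}
For each $j\ge 2$ there is an integer $\rho\ge 1$, with $\log\rho=O(j^2\sqrt{n}\log^2n)$, having
the following property. For any square matrix $G$ of forms of degree $j$, of size $g$,
there exist linear matrices $X_1,\ldots,X_j$ such that
$$G\otimes I_\rho=X_j\cdots X_1,$$
the $j-1$ intermediate spaces being of dimension $2(j+1)g\rho$.
\end{proposition}

\noindent {\it Proof}. With the notation of Lemma \ref{pairing}, let $W^\pm=K^{\rho_0}$, let
$\varepsilon:W^-\ra W^+$ be the identity, and let $W^0=Q\oplus Q'$ be the sum of two copies of
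$K^{w_0\rho_0}$. So $c=2+2w_0$. Define two endomorphisms of $W$ by their non zero components:
$$\begin{array}{lll}
\delta(x): & W^-\stackrel{B'(x)}{\lra}Q', & Q\stackrel{C(x)}{\lra}W^+,\\
\tau(y): & W^-\stackrel{B(y)}{\lra}Q, & Q'\stackrel{C'(y)}{\lra}W^+.
\end{array}$$
Write $\delta=\delta(x)$ and $\tau(y)=\sum_iy_i\tau_i$. Then $[\delta,\tau_i]=x_i\varepsilon$, the
product of any two $\tau_i$'s is zero, and $\varepsilon$ commutes with all these operators. Let
them act on $W^{\otimes q}$ by the Leibniz rule, keeping the same names. The $\tau_i$'s
commute, $[\delta,\tau_i]=x_iE$, and $E$ commutes with $\delta$ and the $\tau_i$'s. So
$\mathrm{ad}(\delta)$ acts on polynomials in $\tau_0,\ldots,\tau_n$ as
$E\sum_ix_i\partial/\partial\tau_i$. Applying it $j$ times to the entries of the constant matrix
$G(\tau)$, we get
$$j!\;G(x)\otimes E^j=\sum_{i=0}^j(-1)^i\binom{j}{i}\delta^{j-i}G(\tau)\delta^i$$
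on $K^g\otimes W^{\otimes q}$. Observe that $\delta$ and the $\tau_i$'s raise the weight by one.
Restrict the identity to $K^g\otimes W_{-j}$, and compose with the inverse of $E^j:W_{-j}\ra W_j$.
With $\rho=h_j$, this expresses $G\otimes I_\rho$ as a sum of $j+1$ terms. Each of them is a product
of $j$ linear matrices, once the constant factors have been absorbed in their neighbours, and its
intermediate spaces are of the form $K^g\otimes W_k$.

Take $q=2cj^2$. By Lemma \ref{weights}, $h_k\le h_0\le 2\rho$ for all $k$. Taking the direct sums of
the intermediate spaces and completing by zeroes, we get the factorization. Finally
$\log\rho\le q\log(c\rho_0)=O(j^2\sqrt{n}\log^2n)$. $\qed$

\subsection{Approximate roots}

An identity $A^d=fI$, with $A$ linear, would define an Ulrich sheaf on $X$. A second application of
Ansatz A gives such an identity up to an error which is confined to a small block.

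\begin{proposition}\label{root}
There is a constant $c=c(d)$ such that for any $q\ge 1$, one can find a non zero graded vector space
$V=\bigoplus_{k\ge 0}V_k$, with $\log\dim V=O(q\sqrt{n}\log^2n)$, and a linear matrix $A:V\ra V$,
satisfying:
\begin{enumerate}
\item $A$ maps $V_k$ to $V_{k-1}\oplus V_k\oplus V_{k+1}$,
\item the matrix $\pi=A^d/f$ is idempotent, and restricts to the identity on $V_{\ge 2d}$,
\item $\dim V_{\ge k}\ge (1-c(k+1)^2/q)\dim V$ for all $k\ge 0$.
\end{enumerate}
\end{proposition}

\noindent {\it Proof}. By Proposition \ref{factor} we can write $fI_\rho=X_d\cdots X_1$, with
linear matrices $X_i:U_{i-1}\ra U_i$, where $U_0=U_d=K^\rho$ and the other $U_i$'s have dimension
$2(d+1)\rho$. Let
$$W^-=U_0,\qquad W^0=U_1\oplus\cdots\oplus U_{d-1},\qquad W^+=U_d,$$
and let $\varepsilon:U_0\ra U_d$ be the identity. Here $c=2d^2$. The $X_i$'s are the
components of an endomorphism $X_*$ of $W$, with $X_*^d=f\varepsilon$ and
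$X_*\varepsilon=\varepsilon X_*=0$. Give $U_i$ the degree $i$ modulo $d$, and let $Y$ be the twisted
sum of $q$ copies of $X_*$. Since $\varepsilon$ has degree zero, $Y$ commutes with $E$. Moreover
$Y$ maps $W_k$ to $W_k\oplus W_{k+1}$, and by (\ref{twisted}),
$$Y^d=fE.$$

We want to specialize $E$ to $1$. For $k\ge 0$, let $P_k\subset W_{-k}$ be the kernel of
$E^{k+1}$, and let $P=\bigoplus_kP_k$. By the Lefschetz decomposition, $W_{\le 1}$ is the direct
sum of the spaces $E^iP_k\simeq P_k$ for $2i-k\le 1$. Define $\phi:W_{\le 1}\ra P$ by
$\phi(E^iv)=v$ for $v\in P_k$. Then $\phi E=\phi$ on $W_{\le -1}$. The restriction of $\phi$ to
$W_{\le 0}$ is surjective, with kernel $(E-1)W_{\le -2}$, and $Y$ maps this kernel to
$(E-1)W_{\le -1}$, which is killed by $\phi$. So there is a unique linear matrix $A_0:P\ra P$ such
that
$$A_0\phi=\phi Y\quad\mathrm{on}\ W_{\le 0}.$$

Let $v\in P_k$. The two components of $Yv$, in $W_{-k}$ and $W_{-k+1}$, are killed by $E^{k+1}$. So
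the first one is in $P_k$ and the second one in $P_{k-1}\oplus EP_{k+1}$. Therefore $A_0$ maps
$P_k$ to $P_{k-1}\oplus P_k\oplus P_{k+1}$. If $k\ge d-1$, then $v,Yv,\ldots,Y^{d-1}v$ all belong
to $W_{\le 0}$, and
$$A_0^dv=\phi(Y^dv)=f\phi(Ev)=fv.$$
In other words $A_0^d\Pi=f\Pi$, where $\Pi$ is the graded projection onto $P_{\ge d-1}$.

Now let $V_k=P_k^{\oplus d}$, and let $A$ permute the $d$ copies of $P$ cyclically, its successive
blocks being $A_0\Pi,A_0,\ldots,A_0,\Pi A_0$. Then (1) is clear. The matrix $A^d$ is block diagonal,
with blocks $\Pi A_0^d\Pi=f\Pi$ and $A_0^i\Pi A_0^{d-i}$ for $0<i<d$. The square of each block is $f$
times that block, and each block acts as $f$ on $P_{\ge 2d}$. This proves (2). Finally
$\dim P_{\ge k}=h_k+h_{k+1}$, so that (3) follows from Lemma \ref{weights}, and
$\dim V\le d(c\rho)^q$. $\qed$

\section{Ulrich sheaves}

\subsection{General construction}

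\noindent {\bf Ansatz B}. We now start from a square matrix $F$ of size $\mu$, such that
\begin{enumerate}
\item the entries of $F$ are forms of the same degree $e$, with $e\equiv 1$ modulo $d$,
\item $F$ is invertible over $S[1/f]$.
\end{enumerate}
Dividing $F$ by a power of $f$, we get an isomorphism $\cO(-1)^\mu\simeq\cO^\mu$ over $\PP^n-X$.
When $e$ is small compared to $n$, its poles can be removed almost for free.

\begin{theorem}\label{linear}
In this situation, some power of $f$ is the determinant of a linear matrix of size at most
$$\mu\cdot\exp O(e^2\sqrt{n}\log^2n).$$
\end{theorem}

\noindent {\it Proof}. Write $e+d-1=\ell=ad$, and let $w=2(\ell+2)$. Apply Proposition \ref{root} for
some $q$, and set $V'=V_{\le 3d}$ and $\nu=\dim V'$. We may assume that $\nu>0$, since otherwise
$A^d=fI$ and $A$ itself will do. By property (3), we can choose $q=O(e^2)$ in such a way that
\begin{equation}\label{room}
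\ell w\nu\le\tfrac12\dim V\le\dim V_{\ge\ell+3d}.
\end{equation}

\smallskip\noindent {\it Step 1: repairing the small block}. On $V\otimes K^\mu$, consider
$$\hat A=A\pi\otimes I_\mu+(1-\pi)\otimes f^{1-a}F.$$
Since $\pi=A^d/f$ is an idempotent commuting with $A$, this matrix is invertible over $S[1/f]$,
with inverse $f^{-1}A^{d-1}\pi\otimes I_\mu+(1-\pi)\otimes f^{a-1}F^{-1}$. Moreover
$$f^a(\hat A-A\otimes I_\mu)=(f-A^d)\otimes F-f^{a-1}A(f-A^d)\otimes I_\mu$$
is a matrix of forms of degree $\ell+1$. By properties (1) and (2), both $1-\pi$ and $A(1-\pi)$ vanish
on $V_{\ge 2d}$ and take their values in $V'$. Hence
\begin{equation}\label{block}
\hat A=A\otimes I_\mu+\iota\,(f^{-a}G)\,p,
\end{equation}
where $\iota$ and $p$ are the inclusion of $V'\otimes K^\mu$ and the graded projection onto it, and
$G$ is a square matrix of size $\nu\mu$ whose entries are forms of degree $\ell+1$.

\smallskip\noindent {\it Step 2: a chain of copies of $\hat A$}. By Proposition \ref{factor}, we have
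$$G\otimes I_\rho=X_{\ell+1}\cdots X_1\quad\mathrm{on}\quad Q=V'\otimes K^\mu\otimes K^\rho,$$
with $\log\rho=O(e^2\sqrt{n}\log^2n)$. We identify each of the $\ell$ intermediate spaces with
$T=K^\mu\otimes K^{w\nu\rho}$. On $H=(V\otimes T)^{\oplus\ell}$ we consider three endomorphisms.
The first two, $\bA$ and $\hat\bA$, act on each summand as $A\otimes 1_T$ and
$\hat A\otimes I_{w\nu\rho}$ respectively. The third one, $N$, maps the $i$-th summand to the next
one by $1_V\otimes X_{i+1}$ for $i<\ell$, and kills the last summand. The matrix
$$C=\hat\bA-N$$
is block triangular, and therefore invertible over $S[1/f]$. By (\ref{block}),
\begin{equation}\label{chain}
C=\bA-N+\bi\,\Gamma\,\bp,
\end{equation}
where $\bi$ and $\bp$ are the inclusion of $H'=(V'\otimes T)^{\oplus\ell}$ and the projection onto it,
and $\Gamma:H'\ra H'$ is the direct sum of $\ell w\nu\rho$ copies of $f^{-a}G$. Only the
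last term of (\ref{chain}) fails to be linear.

\smallskip\noindent {\it Step 3: the chain computes $\Gamma$}. By (\ref{room}), there is a subspace
$V''\subset V_{\ge\ell+3d}$ of dimension $\ell w\nu$. Let $\alpha:V''\ra V$ be the inclusion, and let
$\beta:V\ra V''$ be a constant projection that kills $V_{<\ell+3d}$. Then $\pi\alpha=\alpha$, and
$\beta\pi=\beta$ since $1-\pi$ takes its values in $V'$. As $A^\ell=f^a\pi$, we get
\begin{equation}\label{good}
A^\ell\alpha=f^a\alpha,\qquad\beta A^\ell=f^a\beta.
\end{equation}
Define two linear matrices $\xi:V''\otimes Q\ra H$ and $\eta:H\ra V''\otimes Q$ as follows:
$\xi$ maps to the first summand by $\alpha\otimes X_1$, while $\eta$ is $\beta\otimes X_{\ell+1}$ on
the last summand and zero on the others. Define also $v:V''\otimes Q\ra H$ and
$u:H\ra V''\otimes Q$ by their components, for $1\le i\le\ell$:
$$v_i=f^{-a}A^{\ell-i}\alpha\otimes X_i\cdots X_1,\qquad
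u_i=f^{-a}\beta A^{i-1}\otimes X_{\ell+1}\cdots X_{i+1}.$$
By property (1), $A^{\ell-i}$ maps $V''$ to $V_{>3d}$, and $A^{i-1}$ maps $V'$ to $V_{<\ell+3d}$.
Therefore
\begin{equation}\label{avoid}
\bp v=0,\qquad u\bi=0.
\end{equation}
In particular $Cv=(\bA-N)v$ and $uC=u(\bA-N)$. In these two expressions all the components cancel,
except the first one of $Cv$ and the last one of $uC$, which are computed by (\ref{good}). We obtain
$$Cv=\xi,\qquad uC=\eta,\qquad uCv=\eta v=1_{V''}\otimes f^{-a}G\otimes I_\rho.$$
The last matrix is again the direct sum of $\ell w\nu\rho$ copies of $f^{-a}G$. So we can identify
$V''\otimes Q$ with $H'$, by a constant isomorphism, in such a way that $uCv=\Gamma$.

\smallskip\noindent {\it Step 4: cancellation}. With this identification, set
$M=(1+\bi u)\,C\,(1-v\bp)$. By (\ref{avoid}), the matrices $\bi u$ and $v\bp$ have square zero, so
$M$ is invertible over $S[1/f]$. On the other hand, by (\ref{chain}),
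$$M=C+\bi\eta-\xi\bp-\bi\,\Gamma\,\bp=\bA-N+\bi\eta-\xi\bp$$
is a linear matrix. Its determinant is a form of positive degree and a unit of $S[1/f]$. Since $f$
is irreducible, it is a power of $f$ after rescaling one row. The size of $M$ is
$\mu\,\ell w\nu\rho\dim V$, which satisfies the stated bound. $\qed$

\subsection{Weighted quadrics}

It remains to find matrices $F$ of nearly optimal size and of moderate degree. The constant $\kappa$
enters through the ring
$$\Lambda_b=\ZZ[t]/(1-t^d,(1-t)^b).$$
The following computation can be found in \cite[Theorem 4.3]{DRV} and \cite[Lemma 3.4]{LT}. We
recall the argument.

\begin{lemma}\label{order}
For $b\ge 2$, the additive order of $1-t$ in $\Lambda_b$ is
$$\mu_b=d\prod_{p|d}p^{\lfloor (b-2)/(p-1)\rfloor}.$$
In particular $\mu_b\le d\kappa^b$ and $\log\mu_b=b\log\kappa+O(1)$.
\end{lemma}

\noindent {\it Proof}. Let $z=1-t$. Then $1-t^d=d\,z\,\Sigma$, where
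$$\Sigma=1+\sum_{l\ge 1}\gamma_lz^l,\qquad
\gamma_l=\frac{(-1)^l}{d}\binom{d}{l+1}=\frac{(-1)^l}{l+1}\binom{d-1}{l}.$$
So $mz=0$ in $\Lambda_b$ if and only if the series $m/(d\Sigma)$ has integer coefficients up to
degree $b-2$. The $\gamma_l$'s are integral at the primes that do not divide $d$. If $p$ divides
$d$, the $p$-adic valuation of $\gamma_l$ is at least $-l/(p-1)$, with equality exactly when
$l=p-1$. Hence the coefficient of $z^i$ in $1/\Sigma$ has valuation at least $-i/(p-1)$, with
equality when $p-1$ divides $i$. $\qed$

\medskip
Consider now the quadric $u=x_1y_1+\cdots+x_by_b$, in the polynomial ring $\CC[x,y]$ graded by
$\deg x_i=1$ and $\deg y_i=d-1$.

\begin{proposition}\label{quadric}
For $b\ge 2$ there is a square matrix $Z$ over $\CC[x,y]$, of size at most $2bd^2\kappa^b$, whose
entries are homogeneous of some degree $e_0\equiv 1$ modulo $d$, and such that $Z^d=u^{e_0}I$.
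\end{proposition}

\noindent {\it Proof}. Let $R=\CC[x,y,1/u]$. Its degree zero part $R_0$ is a noetherian ring of
dimension $2b-1$. The relation $\sum_ix_i(y_i/u)=1$ shows that $R_1R_{-1}=R_0$. So $R_1$ is an
invertible $R_0$-module, and $R_i$ is its $i$-th tensor power. The class $t=[R_{-1}]$ in $K_0(R_0)$
satisfies $t^d=1$, because $u$ is a unit. It also satisfies $(1-t)^b=0$, because the Koszul complex
of $x_1,\ldots,x_b$ over $R$ is exact. Let $m=2b\mu_b$. By Lemma \ref{order}, the module
$R_1^{\oplus m}$ is stably free. By Bass's cancellation theorem \cite{bass}, a stably free module
over a noetherian ring is free when its rank is larger than the dimension. So there is a matrix $Z_0$
of size $m$, with entries in $R_1$, which is invertible over $R$.

The cyclic block matrix with $d$ blocks $Z_0,\ldots,Z_0,uZ_0^{1-d}$ has entries in $R_1$, and its
$d$-th power is $uI$. We multiply it by $u^a$ to clear the denominators, and we let $e_0=ad+1$.
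$\qed$

\medskip
We have no good control on $e_0$, so we can only use this for a fixed value of $b$. Many such blocks
will have to be added, and the degree must grow slowly in the process.

\begin{lemma}\label{sum}
Let $u,v\in S$ be forms of degree $d$. Let $Z_1,Z_2$ be square matrices of sizes $m_1,m_2$, whose
entries are forms of degree $e$. Suppose that $Z_1^D=u^kI$ and $Z_2^D=v^kI$, where $De=dk>0$. Then
there is a square matrix $Z$ of size $(6D)^7m_1m_2$, whose entries are forms of degree
$e'=e+d\lceil e/6d\rceil$, such that $Z^{6D}=(u+v)^{k'}I$, where $6De'=dk'$.
\end{lemma}

\noindent {\it Proof}. Let $h=\lceil e/6d\rceil$. Then $6Dh\ge k$, so $k'=6k+6Dh\ge 7k$.
If $a+a'=k'$, it follows that $\lfloor a/k\rfloor+\lfloor a'/k\rfloor\ge 6$. Hence
$$(u+v)^{k'}=\sum_{i=0}^6u^{ik}v^{(6-i)k}g_i(u,v)$$
for some complex binary forms $g_i$ of degree $6Dh$. Each $g_i$ is a product of $6D$ binary forms
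$g_{il}$ of degree $h$. Replace $Z_1$ and $Z_2$ by the commuting matrices $Z_1\otimes I$ and
$I\otimes Z_2$. Since $u^{ik}v^{(6-i)k}I=Z_1^{iD}Z_2^{(6-i)D}$, the $i$-th term of the sum is a
product of $6D$ elements of the commutative ring $S[Z_1,Z_2]$. Each of them is of the form
$Z_1g_{il}(u,v)$ or $Z_2g_{il}(u,v)$, and has degree $e'$. Let $Y_i$ be the cyclic matrix of size
$6D$, over that ring, with these elements as entries. Then $Y_i^{6D}$ is the $i$-th term times the
identity. By (\ref{twisted}), the twisted sum $Z$ of $Y_0,\ldots,Y_6$ has the required properties.
$\qed$

\subsection{Arbitrary hypersurfaces}

We can now prove our main result. The case $s=n+1$, which corresponds to the empty linear
space, applies to every hypersurface.

\begin{theorem}\label{main}
Fix $d\ge 2$ and $\epsilon>0$. For $n$ large enough in terms of $d$ and $\epsilon$, the following
holds. Let $f\in K[x_0,\ldots,x_n]$ be an irreducible form of degree $d$, belonging to an ideal
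generated by $s\le n+1$ linear forms. Then $f^r$ is the determinant of a linear matrix over $K$,
for some integer
$$1\le r\le\kappa^{s+\epsilon n}.$$
\end{theorem}

\noindent {\it Proof}. Write $f=l_1f_1+\cdots+l_sf_s$, where the $l_i$'s are linear forms. Fix an
integer $b\ge 2$, and divide this sum into $B=\lceil s/b\rceil$ blocks of at most $b$ terms. For the
sum $u$ of each block, substitution in Proposition \ref{quadric} gives a matrix $Z$ of forms of degree
$e_0$, of size at most $2bd^2\kappa^b$, such that $Z^d=u^{e_0}I$. Here $e_0$ depends only on $b$ and
$d$. Add empty blocks, with $u=0$ and $Z=0$ of size one, until the number of blocks is a power of two,
say $2^J<2B$.

Combine the blocks two at a time by Lemma \ref{sum}, along a binary tree. After $i$ rounds we have
$2^{J-i}$ matrices, with exponent $D_i=6^id$ and degree $e_i\equiv 1$ modulo $d$. Since
$e_{i+1}+6d\le\frac{7}{6}(e_i+6d)$ and $\log_2\frac{7}{6}<0.23$, we get
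$$e_J=O_{b,d}(n^{0.23}).$$
The final matrix $F$ has a power which is a power of $f$ times the identity, so it satisfies
Ansatz B. Its size $\mu$ is bounded by
$$\log\mu\le B\log(2bd^2\kappa^b)+7\sum_{i=1}^J2^{J-i}\log(6^id)
\le B\,\big(b\log\kappa+\log b+O(1)\big).$$
Theorem \ref{linear} now gives
$$\log r(f)\le s\log\kappa+O\Big(\frac{n\log b}{b}\Big)+O_{b,d}(n^{0.97}).$$
We conclude by first choosing $b$ large, and then $n$. $\qed$

\subsection{Generic and Fermat hypersurfaces}

Let $\Omega=\PP^n-X$ and $t=[\cO_\Omega(-1)]$. If $f^r$ is a linear determinant, then
$\cO_\Omega(-1)^{rd}$ is trivial, and therefore
\begin{equation}\label{torsion}
rd\,(1-t)=0\quad\mathrm{in}\ K_0(\Omega).
\end{equation}
This is the obstruction of \cite{DRV}, where a slightly more precise version of the first assertion
below is proved. By the \emph{generic form} of degree $d$ we mean the form whose coefficients are
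indeterminates, over the field $K$ that they generate over $\CC$. A determinantal representation of
one of its powers is thus a universal formula, depending rationally on the coefficients.

\begin{lemma}\label{lower}
Suppose that $f^r$ is the determinant of a linear matrix over $K$.
\begin{enumerate}
\item If $K=\CC$ and $X$ is smooth, then $\mu_b$ divides $rd$ for $b=\lfloor (n+1)/2\rfloor$.
\item If $f$ is the generic form, then $\mu_{n+1}$ divides $rd$.
\end{enumerate}
\end{lemma}

\noindent {\it Proof}. (1) The variety $\Omega$ is the quotient of the Milnor fiber
$\{f=1\}\subset\CC^{n+1}$ by the free action of the $d$-th roots of unity, and $\cO_\Omega(-1)$ is the
associated line bundle. The Milnor fiber is $(n-1)$-connected \cite{milnor}. Since $2b-1\le n$, it
receives an equivariant continuous map from the unit sphere of $\CC^b$. Pull (\ref{torsion}) back to
the quotient of this sphere. This is a lens space, whose topological $K$-ring is $\Lambda_b$
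\cite[Section 2.7]{atiyah}, so Lemma \ref{order} applies.

(2) The universal hypersurface, in the product of $\PP^n$ with the affine space of forms, is a vector
bundle over $\PP^n$. So its Grothendieck group is generated by the classes of the $\cO(i)$'s. The
same is true for its generic fiber $X$, because coherent sheaves extend. The localization sequence
$$K_0(X)\lra K_0(\PP^n_K)\lra K_0(\Omega)\lra 0$$
then shows that $K_0(\Omega)=\Lambda_{n+1}$, and we use Lemma \ref{order} again. $\qed$

\medskip
The Fermat form $x_0^d+\cdots+x_n^d$ belongs to an ideal generated by $\lceil (n+1)/2\rceil$ linear
forms, as one sees by grouping its terms in pairs. Comparing Theorem \ref{main} with Lemma
\ref{lower}, we deduce:

\begin{corollary}
Fix $d\ge 2$ and let $n$ tend to infinity.
\begin{enumerate}
\item For the generic form of degree $d$, we have $r(f)=\kappa^{n+o(n)}$.
\item For the Fermat form, we have $r(f)=\kappa^{n/2+o(n)}$. The same holds for smooth complex
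hypersurfaces containing a linear space of dimension $n/2-o(n)$.
\item For all smooth complex hypersurfaces, $\kappa^{n/2-O(1)}\le r(f)\le\kappa^{n+o(n)}$.
\end{enumerate}
\end{corollary}

The numbers $p^{1/(p-1)}$ decrease with $p$. Since $3^{1/2}<2$ and $7^{1/6}<\sqrt{2}$, we can compare
with the rank of the spinor bundles.

\begin{corollary}
Let $d$ be a power of an odd prime $p$. There exists $\gamma<\sqrt{2}$ such that for $n$ large,
the Fermat hypersurface of degree $d$ in $\PP^n$ is the set-theoretic support of an Ulrich sheaf of
multiplicity at most $\gamma^n$. If $p\ge 7$, this is true of every irreducible hypersurface of
degree $d$ in $\PP^n$.
\end{corollary}

\noindent {\it Remarks}.
\begin{enumerate}
\item The difference between these sheaves and Ulrich bundles is already visible on the conic
$f=x_0x_2-x_1^2$. Let
$$M=\begin{pmatrix}A&B\\0&A\end{pmatrix},\qquad A=\begin{pmatrix}x_0&x_1\\x_1&x_2\end{pmatrix},
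\qquad B=\begin{pmatrix}x_0&0\\0&0\end{pmatrix}.$$
Then $\det M=f^2$, but $-x_0x_2^2/f^2$ is an entry of $M^{-1}$, so $f$ does not kill the
cokernel. The proof of Theorem \ref{linear} uses long triangular chains of the same kind, and
it gives no bound on the rank of Ulrich bundles on $X$ itself.
\item We have not estimated the term $o(n)$. For this one would need a bound on the degree $e_0$ in
Proposition \ref{quadric}, in terms of $b$.
\item For a very general complex hypersurface of degree $d\ge 3$, our results leave the rate between
$\sqrt{\kappa}$ and $\kappa$. The proof of Lemma \ref{lower}(2) does not cover this case, since new
classes may appear in $K_0(X)$ over the algebraic closure of $K$. Is the rate still equal to $\kappa$?
\end{enumerate}

\end{document}
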